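\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tow}{\mathrm{tow}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}

\begin{document}

\title[Reducibility of lattices]{On the decidability of reducibility for lattices in products of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, if a cocompact lattice in the product of the automorphism groups of two connected graphs is virtually a direct product, then the index of that direct product is bounded by a computable function of the valency, the number of orbits and the orders of the stabilizers. Hence it is decidable whether a finite complete square complex is finitely covered by a product of two graphs. This answers a question of Wise, and it solves the finiteness problem for groups generated by bireversible automata. The bound is a tower of exponentials whose height is linear in the valency, and we show that such a height is necessary.
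\end{abstract}

\maketitle

\section{Introduction}
Wise~\cite{Wise} and Burger and Mozes~\cite{BM} discovered that a group acting freely and cocompactly on a product of two trees can be very far from a direct product: it can fail to be residually finite, and it can even be simple. Such a group is described by a finite square complex. Wise asked whether an algorithm can tell from the complex if the group is reducible, see~\cite[Section~10]{Wise} and~\cite[Section~4]{Caprace}. We show that the answer is positive.

The algorithm comes from a bound which holds for arbitrary graphs. Let $d,k,s$ be positive integers and let $\Gamma_1,\Gamma_2$ be connected graphs, finite or infinite, of valency at most $d$. We call $G\le\Aut(\Gamma_1)\times\Aut(\Gamma_2)$ a \textbf{$(d,k,s)$-lattice} if its action on $V\Gamma_1\times V\Gamma_2$ has at most $k$ orbits and has stabilizers of order at most $s$. We denote by $N_i$ the kernel of the action of $G$ on $\Gamma_i$, and we say that $G$ is \textbf{reducible} if $N_1N_2=N_1\times N_2$ has finite index in $G$. Finally, we put $\tow(0,x)=x$ and $\tow(h+1,x)=2^{\tow(h,x)}$.

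\begin{teo}\label{thrm:main1}
There is an absolute constant $c$ with the following property. Let $G$ be a reducible $(d,k,s)$-lattice, let $i\in\{1,2\}$ and let $v\in V\Gamma_i$. Then both $|G:N_1N_2|$ and $|G_v:N_i|$ are at most $\tow(ckd,s)$.
\end{teo}

\begin{cor}\label{cor:main}
There are algorithms which decide
\begin{enumerate}
\item\label{cor:1} whether a given finite complete square complex has a finite cover that is a product of two graphs;
\item\label{cor:2} whether a given bireversible automaton generates a finite group.
\end{enumerate}
\end{cor}

\begin{teo}\label{thrm:main2}
For every $h\ge1$, there is a bireversible automaton with $3h$ states and $2h$ letters which generates a finite group of order at least $\tow(h,1)$.
\end{teo}

Complete square complexes and bireversible automata are defined in Sections~\ref{secCSC} and~\ref{secAut}. The automaton in Theorem~\ref{thrm:main2} gives a reducible $(6h,1,1)$-lattice with $|G_v:N_1|\ge\tow(h,1)$. So, for $k=s=1$, Theorem~\ref{thrm:main1} is best possible up to the value of $c$.

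Our proof of Theorem~\ref{thrm:main1} uses the following consequence of the classification of the finite simple groups.

\begin{teo}[\cite{BGP}, Theorem~5.4]\label{thrm:BGP}
If no prime divisor of the order of a finite simple group $T$ exceeds $q$, then $|T|\le q^{q^2}$.
\end{teo}

Reducibility can always be confirmed by a finite search, so the difficulty is to certify irreducibility. Burger and Mozes~\cite[Section~1]{BM} derived a sufficient condition from the Thompson-Wielandt theorem when the local action is primitive. When it is $2$-transitive, the work of Trofimov and Weiss~\cite{TW} gives a complete test, see~\cite[Section~4]{Caprace}. Lattices of small valency have been examined in~\cite{JW,Radu}. For automata, the finiteness problem was raised in~\cite{GNS}. It is undecidable for automaton semigroups~\cite{Gillibert}, partial criteria are given in~\cite{AKLMP}, and Klimann~\cite{Klimann} solved it for invertible reversible automata with two states or two letters. To the best of our knowledge, neither part of Corollary~\ref{cor:main} was known without restrictions on the local action or on the size.

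Our method is the normal quotient argument that Barbieri, Grazian and Spiga use in~\cite[Section~4.2]{BGS} to bound the number of fixed edges of an automorphism, following Poto\v{c}nik and Spiga~\cite{PS} and earlier work of Praeger and Xu~\cite{PX}. There one factors out a minimal normal $2$-subgroup. Either the local action survives and the induction continues, or the graph is small, or it is a Praeger-Xu graph. We run this dichotomy along a chief series of the finite group $G/N_1N_2$, on the two graphs at once. The local actions can change only a bounded number of times. At an abelian chief factor, the part of the stabilizer that is lost looks as it does in a Praeger-Xu graph: up to bounded index, it is abelian of bounded exponent. Such a group is large only if it needs many generators, and the action on the other graph prevents this. Non-abelian chief factors require a separate argument, which rests on Lemma~\ref{rate}.

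The theorem is related to a question of Spiga, recorded in~\cite{PTV}: is the exponent of a vertex-stabilizer of a finite connected vertex-transitive graph bounded in terms of the valency? The interplay between exponent, number of generators and order is also studied in~\cite{BS}. We do not answer that question, since our treatment of non-abelian chief factors needs both graphs.

\subsection{Structure of the paper}
Section~\ref{secPlayers} fixes the notation and explains how square complexes and automata give rise to lattices. Section~\ref{secPrelim} contains the auxiliary lemmas. Theorem~\ref{thrm:main1} and Corollary~\ref{cor:main} are proved in Section~\ref{secMain1}, and Theorem~\ref{thrm:main2} in Section~\ref{secMain2}.

\section{The players}\label{secPlayers}

\subsection{Basic group-theoretic notions}
A quantity is \textbf{$(x_1,\dots,x_n)$-bounded} if it is at most $\tow(c_0,x_1+\dots+x_n)$ for some absolute constant $c_0$. Sums, products, powers and factorials of bounded quantities are bounded.

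\begin{lem}\label{fg}
Let $X$ be a group generated by $r$ elements and let $n\ge1$. Each subgroup of index at most $n$ is generated by at most $rn$ elements, and the intersection of all these subgroups has $(r,n)$-bounded index. In particular, if $X$ is a permutation group whose orbits have length at most $n$, then $|X|$ is $(r,n)$-bounded.
\end{lem}
\begin{proof}
The first assertion is Schreier's lemma. There are at most $(n!)^r$ homomorphisms $X\to\Sym(n)$, and every subgroup of index at most $n$ contains the kernel of one of them. So the intersection has index at most $(n!)^{(n!)^r}$.
\end{proof}

We also use the fact that a strictly decreasing chain of subgroups of $\Sym(d)$ has fewer than $3d/2$ steps~\cite{CST}.

\subsection{Basic graph-theoretic notions}\label{secGraphs}
The graphs on which our groups act are simple and undirected. An \textbf{arc} is an ordered pair of adjacent vertices. Let $G$ act, not necessarily faithfully, on a connected graph $\Gamma$ of valency at most $d$. For $X\le G$, we write $X_v$ and $X_{vw}$ for the stabilizers of a vertex $v$ and of an arc $(v,w)$. The \textbf{local group} $X_v^{\Gamma(v)}$ is the permutation group induced by $X_v$ on the neighbourhood $\Gamma(v)$, and $X_v^{[1]}$ is the kernel of this action.

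Connectedness is used mostly in the following form.
\begin{equation}\label{conn}
\text{If $X_v\le G_v$ and $X_v\le X_w$ for every arc $(v,w)$, then each $X_v$ acts trivially on $\Gamma$.}
\end{equation}
Here $(X_v)_{v\in V\Gamma}$ is any family of subgroups; the hypothesis forces them to be all equal. Also, an automorphism of prime order $p>d$ fixes every neighbour of each of its fixed vertices. Hence, if $G_v$ induces a finite group on $\Gamma$, the prime divisors of its order are at most $d$.

For $N\unlhd G$, the \textbf{normal quotient} $\Gamma/N$ has the $N$-orbits as its vertices, two distinct orbits being adjacent when an edge of $\Gamma$ joins them. It is connected and has valency at most $d$. We write $K(N)$ for the kernel of the action of $G$ on $\Gamma/N$. The groups $N$ and $K(N)$ have the same orbits, so
\begin{equation}\label{frattini}
K(N)=NK(N)_v\quad\text{for every }v\in V\Gamma.
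\end{equation}
The stabilizer of the vertex $v^N$ in $G/K(N)$ is isomorphic to $G_v/K(N)_v$.

\subsection{Complete square complexes}\label{secCSC}
A \textbf{complete square complex} is a connected square complex $Y$ in which the link of every vertex is a complete bipartite graph. Its universal cover is a product $\Gamma_1\times\Gamma_2$ of two trees~\cite{Wise}, on which $\pi_1Y$ acts freely. Suppose that $Y$ has $k$ vertices, each of valency at most $d$. The elements of $\pi_1Y$ which do not interchange the two factors form a subgroup $G$ of index at most $2$, and $G$ is a $(d,2k,1)$-lattice.

If $G$ is reducible, then $N_1N_2$ corresponds to a finite cover of $Y$ which is a product of two graphs (here loops and multiple edges are allowed). Conversely, the fundamental group of such a cover is contained in $N_1N_2$.

\subsection{Bireversible automata}\label{secAut}
An \textbf{automaton} $\mathcal A$ consists of a finite set $Q$ of \textbf{states}, a finite set $\Sigma$ of \textbf{letters} and a map
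\[
Q\times\Sigma\to\Sigma\times Q,\qquad (q,x)\mapsto(x\cdot q,\;q|x).
\]
It is \textbf{bireversible} if this map is a bijection, $x\mapsto x\cdot q$ is a bijection for each $q$, and $q\mapsto q|x$ is a bijection for each $x$.

A state $q$ reads a word $w\in\Sigma^*$ from the left. On reading $x$, it outputs $x\cdot q$ and turns into $q|x$. We write $w\cdot q$ for the output and $q|w$ for the final state. For words of states, we define $w\cdot(qu)=(w\cdot q)\cdot u$ and $(qu)|w=(q|w)\,(u|(w\cdot q))$. Then, for $u\in Q^*$ and $w,w'\in\Sigma^*$,
\begin{equation}\label{cocycle}
(ww')\cdot u=(w\cdot u)\,(w'\cdot(u|w)),\qquad u|(ww')=(u|w)|w'.
\end{equation}
Suppose that $\mathcal A$ is bireversible. Then $u\mapsto u|w$ permutes $Q^n$ for all $w$ and $n$, and each state permutes $\Sigma^*$. The states generate a subgroup $\langle\mathcal A\rangle$ of $\Sym(\Sigma^*)$.

Consider the group
\[
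G=\langle\, Q\sqcup\Sigma\mid qx=(x\cdot q)(q|x)\text{ for }q\in Q,\ x\in\Sigma\,\rangle.
\]
By~\cite{GM}, its presentation complex is a complete square complex, and $G$ is a $(d,1,1)$-lattice with $d=2\max\{|Q|,|\Sigma|\}$. The trees $\Gamma_1$ and $\Gamma_2$ are the Cayley graphs of the free groups $\langle\Sigma\rangle$ and $\langle Q\rangle$. The stabilizer of the base vertex $v$ of $\Gamma_1$ is $\langle Q\rangle$, and it induces $\langle\mathcal A\rangle$ on $\Sigma^*\subseteq V\Gamma_1$. The next fact is known, see~\cite{BK}.

\begin{lem}\label{automaton}
With this notation, $\langle\mathcal A\rangle\cong G_v/N_1$.
\end{lem}
\begin{proof}
Let $P$ be the kernel of the action of $\langle Q\rangle$ on $\Sigma^*$, so that $N_1\le P$. Let $g\in P$ and $x\in\Sigma$. Moving $x$ through $g$ by the relations gives $gx=xg'$, where $g'\in P$ is no longer than $g$ as a word in $Q^{\pm1}$. So conjugation by $x$ maps the finite set of elements of $P$ of length at most $n$ into itself, and hence onto itself. Thus $P\unlhd G$. Since $P$ fixes $v$ and $G$ is transitive on $V\Gamma_1$, we get $P=N_1$.
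\end{proof}

\section{Preliminary results}\label{secPrelim}

\subsection{Lattices}
The first lemma is standard; compare~\cite[Lemma~3.2]{BGS}.

\begin{lem}\label{generators}
Let $X$ act on a connected graph of valency at most $d$, with at most $k$ orbits on vertices and with vertex-stabilizers of order at most $s$. Then $X$ is generated by at most $kd+s$ elements. In particular, this holds for $X=G_v$, where $G$ is a $(d,k,s)$-lattice and $v\in V\Gamma_i$.
\end{lem}
\begin{proof}
Let $F$ be a set of orbit representatives and fix $u\in F$. For each neighbour $w$ of a vertex of $F$, choose $t_w\in X$ with $w\in F^{t_w}$. Let $X_0$ be generated by $X_u$ and the elements $t_w$. The set $F^{X_0}$ is closed under taking neighbours, so it contains every vertex. Hence $u^{X_0}=u^X$ and $X_0=X$. For the last assertion, let $G_v$ act on the other graph.
\end{proof}

For trees, the next lemma is part of~\cite[Proposition~1.2]{BM}.

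\begin{lem}\label{reducible}
Let $G$ be a $(d,k,s)$-lattice, let $i\in\{1,2\}$ and let $v\in V\Gamma_i$. Then $G$ is reducible if and only if $|G_v:N_i|$ is finite.
\end{lem}
\begin{proof}
We may take $i=1$. We have $(N_1N_2)_v=N_1(N_2)_v$ and $|(N_2)_v|\le s$. So $|G_v:N_1|$ is finite when $G$ is reducible.

Suppose that $|G_v:N_1|$ is finite. Then $N_1$ acts on $\Gamma_2$ with finitely many orbits and finite stabilizers, so it is finitely generated. Let $w\in V\Gamma_2$. All $G_w$-conjugates of an element of $N_1$ move $w$ by the same distance, so there are finitely many of them. Therefore a subgroup of finite index in $G_w$ centralizes $N_1$ and fixes a vertex in each $N_1$-orbit on $V\Gamma_2$. This subgroup lies in $N_2$. It follows that $N_2$ has finitely many orbits on $V\Gamma_1$. Thus $N_1N_2$ has finitely many orbits on $V\Gamma_1\times V\Gamma_2$, and so it has finite index in $G$.
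\end{proof}

The finite group $G/N_1N_2$ is nearly the product of two vertex-stabilizers. We record the arithmetic consequence.

\begin{lem}\label{divides}
Let $G$ be a reducible $(d,k,s)$-lattice, let $v_1\in V\Gamma_1$ and let $v_2\in V\Gamma_2$. There is a positive integer $k'\le k\cdot s!$ such that, whenever $N_1N_2\le N\unlhd G$,
\[
|G:N|\quad\text{divides}\quad k'\,|G_{v_1}N:N|\,|G_{v_2}N:N|.
\]
Moreover, the composition factors of $G/N_1N_2$ have $(d,k,s)$-bounded order.
\end{lem}
\begin{proof}
Let $H_i$ be the image of $G_{v_i}$ in $\bar G=G/N_1N_2$. There are at most $k$ double cosets $H_1\bar gH_2$ in $\bar G$. An element of $G$ which preserves $u_1^{N_2}$ and $u_2^{N_1}$, where $u_i\in V\Gamma_i$, can be multiplied by an element of $N_1N_2$ so as to fix $u_1$ and $u_2$. Hence $H_1$ meets each conjugate of $H_2$ in at most $s$ elements. The double cosets therefore have sizes $|H_1||H_2|/s_j$ with $1\le s_j\le s$. Put $k'=\sum_j s!/s_j$. The proportion of $\bar G$ occupied by any double coset is then an integer multiple of $1/k'$.

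Now let $A_i$ be the image of $G_{v_i}$ in $G/N$. The preimage of $A_1A_2$ in $\bar G$ is a union of double cosets. So, for some integer $n\ge1$,
\[
\frac{|A_1||A_2|}{|A_1\cap A_2|}=\frac{n}{k'}\,|G:N|,
\]
and the first assertion follows. As $H_i$ is a quotient of $G_{v_i}/N_i$, the prime divisors of $|\bar G|$ are at most $\max\{d,k'\}$. Now apply Theorem~\ref{thrm:BGP}.
\end{proof}

\subsection{Normal subgroups}
The two lemmas of this section concern a single graph. The first takes the place of the characterization of the Praeger-Xu graphs by a non-semiregular abelian normal subgroup, see~\cite[Lemma~2.3]{BGS}.

\begin{lem}\label{kernel}
Let $\Delta$ be a connected graph of valency at most $d$, let $G\le\Aut(\Delta)$ have finite vertex-stabilizers, let $M\unlhd G$ and let $D=K(M)$. Suppose that every $D_v$ is generated by at most $r$ elements, and that one of the following holds:
\begin{enumerate}[(i)]
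\item\label{small} $|M_v|\le t$ for every $v\in V\Delta$;
\item\label{abelian} $M$ is a finite abelian minimal normal subgroup of $G$ (in this case put $t=1$).
\end{enumerate}
Then $|D_v|$ is $(d,r,t)$-bounded for every $v\in V\Delta$.
\end{lem}
\begin{proof}
In case~\ref{abelian}, we may assume that some $M_v$ is non-trivial, for otherwise~\ref{small} applies. Then $M$ is an elementary abelian $p$-group with $p\le d$. Put $e=t!$ in case~\ref{small} and $e=p$ in case~\ref{abelian}.

In case~\ref{small}, let $E(v)$ consist of the elements of $D_v^{[1]}$ which centralize $M_w$ for every $w\in\{v\}\cup\Delta(v)$. In case~\ref{abelian}, let $E(v)=D_v^{[1]}$. In both cases $|D_v:E(v)|\le d!\,(t!)^{d+1}$. Define
\[
Y=\bigcap_{v\in V\Delta}ME(v),\qquad X(v)=Y\cap E(v).
\]
Then $M\le Y\unlhd G$. By~\eqref{frattini}, $D/M$ is generated by at most $r$ elements and $|D:ME(v)|\le|D_v:E(v)|$. So Lemma~\ref{fg} shows that $|D:Y|$ is $(d,r,t)$-bounded, and hence so is $|D_v:X(v)|$. By the modular law,
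\[
Y=MX(v)\quad\text{and}\quad Y_v=M_vX(v).
\]

We claim that $X(v)$ centralizes $M_w$ for every $w\in\{v\}\cup\Delta(v)$. Only case~\ref{abelian} needs an argument. Each $M_v$ is normalized by $Y=MX(v)$, and for every arc $(v,w)$ we have
\[
[M_v,Y]=[M_v,X(v)]\le M_v^{[1]}\le M_w.
\]
By Clifford's theorem, $M$ is a completely reducible $Y$-module. Hence $[M_v,Y]=[M_v,Y,Y]\le[M_w,Y]$, and~\eqref{conn} gives $[M_v,Y]=1$ for every $v$. So the centralizer of $Y$ in $M$ is a non-trivial normal subgroup of $G$. It is therefore equal to $M$, and the claim follows.

Let $(v,w)$ be an arc. We have $X(v)\le Y_w=M_wX(w)$, and both $X(v)$ and $X(w)$ centralize $M_w$. Hence $X(v)\le\mathbf Z(M_w)X(w)$. For a group $A$, let $W(A)$ be the subgroup generated by the commutators and the $e$th powers. As $\mathbf Z(M_w)$ is central in $\mathbf Z(M_w)X(w)$ and has exponent dividing $e$, we obtain
\[
W(X(v))\le W(\mathbf Z(M_w)X(w))=W(X(w)).
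\]
By~\eqref{conn}, each $X(v)$ is abelian of exponent dividing $e$. By Lemma~\ref{fg}, it has a $(d,r,t)$-bounded number of generators. So $|X(v)|$ and $|D_v|$ are $(d,r,t)$-bounded.
\end{proof}

We turn to non-abelian chief factors. Let $N/L=\prod_{\omega\in\Omega}T_\omega$ be a chief factor of a group $G$, where $G/L$ is finite and each $T_\omega$ is isomorphic to the non-abelian simple group $T$. Then $G$ acts transitively on $\Omega$. Let $B$ be the kernel of this action, let $\pi_\omega\colon B\to\Aut(T_\omega)$ be given by conjugation, and let
\begin{equation}\label{pi}
\pi=(\pi_\omega)_{\omega\in\Omega}\colon B\to\prod_{\omega\in\Omega}\Aut(T_\omega).
\end{equation}
The next lemma says that, if the vertex-stabilizers have only long orbits on $\Omega$, then $\pi(B_v)$ is small. We distribute $\log|\pi(B_v)|$ among the coordinates by means of a random ordering, as in the definition of the Shapley value~\cite{Shapley}. The last case of the proof is an argument of the kind used by Wielandt for subnormal subgroups.

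\begin{lem}\label{rate}
Let $\Gamma$ be a connected graph of valency at most $d$, and let $G\le\Aut(\Gamma)$ have finite vertex-stabilizers and at most $k$ orbits on $V\Gamma$. With the notation above, suppose that every orbit of every vertex-stabilizer on $\Omega$ has length at least $\ell$. Then, for every $v\in V\Gamma$,
\[
\log_2|\pi(B_v)|\le\frac{\kappa\,|\Omega|}{\ell},\qquad\text{where }\kappa=a^2(akd^3+d!)\text{ and }a=|\Aut(T)|.
\]
\end{lem}
\begin{proof}
Choose a total order $\prec$ on $\Omega$ uniformly at random. For $X\le B$ and $\omega\in\Omega$, put
\[
J_\omega(X)=\pi_\omega\Big(X\cap\bigcap_{\omega'\prec\omega}\ker\pi_{\omega'}\Big).
\]
For every choice of the order, $J_\omega(X)$ is increasing in $X$ and
\begin{equation}\label{chain}
|\pi(X)|=\prod_{\omega\in\Omega}|J_\omega(X)|.
\end{equation}

For an arc $(v,w)$, let $\delta(v,w,\omega)$ be the probability that $J_\omega(B_{vw})\ne J_\omega(B_v)$. The function $\delta$ is constant on the $G$-orbits of triples $(v,w,\omega)$. Since $|B_v:B_{vw}|\le d$, equation~\eqref{chain} shows that the two groups differ for at most $\log_2d$ values of $\omega$. Thus $\sum_{\omega}\delta(v,w,\omega)\le d$. The orbits of $G_{vw}$ on $\Omega$ have length at least $\ell/d$, and $G$ has at most $kd$ orbits on arcs. Therefore the sum of $\delta$ over a set of representatives of the $G$-orbits of triples is at most $kd^3/\ell$.

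Fix $\omega\in\Omega$, and let $C$ be the centralizer of $T_\omega$ in $G$. It has index at most $a$ in the stabilizer of $\omega$. So the sum of $\delta(v,w,\omega)$ over representatives $(v,w)$ of the $C$-orbits on arcs is at most
\[
\varepsilon:=akd^3/\ell.
\]

Fix also $\tau\in\Aut(T_\omega)$ with $\tau\neq1$, and let $P(v)$ be the probability that $\tau\in J_\omega(B_v)$. The function $P$ is constant on $C$-orbits. As $J_\omega(B_{vw})\le J_\omega(B_w)$, we have $P(v)\le P(w)+\delta(v,w,\omega)$ for every arc $(v,w)$. Any two $C$-orbits are joined by a sequence of distinct $C$-orbits in which consecutive terms are joined by an arc of $\Gamma$. These arcs lie in distinct $C$-orbits. Consequently
\begin{equation}\label{flat}
P(v)\le P(u)+\varepsilon\quad\text{for all }u,v\in V\Gamma.
\end{equation}
We now find a vertex $u$ with $P(u)\le d!/\ell$. Write $I=\Inn(T_\omega)=\pi_\omega(N)$, and recall that every non-trivial subgroup of $\Aut(T_\omega)$ normalized by $I$ contains $I$.

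\smallskip
\noindent\textsc{Suppose $I\not\le\pi_\omega(B_u)$ for some $u$.}
The $I$-conjugates of $\tau$ generate a subgroup containing $I$, so one of them lies outside $\pi_\omega(B_u)$. After replacing $u$ by a vertex in the same $N$-orbit, we have $\tau\notin\pi_\omega(B_u)$. Then $P(u)=0$.

\smallskip
\noindent\textsc{Suppose $\pi_\omega(B_u^{[1]})=1$ for some $u$.}
Let $X=B_u\cap\ker\pi_\omega$. Since $[X,G_u^{[1]}]\le B_u^{[1]}\le X$, the group $G_u^{[1]}$ normalizes $X$. Hence $B_u\cap\ker\pi_{\omega'}=X$ for every $\omega'$ in the $G_u^{[1]}$-orbit of $\omega$. So $J_\omega(B_u)=1$ unless $\omega$ is the first point of this orbit with respect to $\prec$. The orbit has length at least $\ell/d!$, whence $P(u)\le d!/\ell$.

\smallskip
\noindent\textsc{Suppose that neither case occurs.}
Then $I\le\pi_\omega(B_u^{[1]})$ for every $u$. Call a finite subgroup $X$ of $B$ \emph{full} if $I\le\pi_\omega(X)$. The intersection of two full normal subgroups of $X$ contains their commutator, and so it is full, because $I$ is perfect. Thus a full group $X$ has a unique smallest full normal subgroup $R(X)$. If $X_0$ is a full normal subgroup of $X$, then $R(X_0)\unlhd X$ by uniqueness, and it follows that $R(X_0)=R(X)$. For an arc $(v,w)$, this gives
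\[
R(B_v)=R(B_v^{[1]})=R(B_{vw})=R(B_w^{[1]})=R(B_w).
\]
Now~\eqref{conn} yields $R(B_v)=1$, which is absurd.

\smallskip
By~\eqref{flat}, we have $P(v)\le\varepsilon+d!/\ell$ for every $v$. Summing over $\tau$, the probability that $J_\omega(B_v)\ne1$ is at most $a(\varepsilon+d!/\ell)$. Hence the expected value of $\log_2|J_\omega(B_v)|$ is at most $\kappa/\ell$. This holds for every $\omega$, and the lemma follows from~\eqref{chain}.
\end{proof}

\section{Proof of Theorem~\ref{thrm:main1}}\label{secMain1}
Let $G$ be a reducible $(d,k,s)$-lattice and put $r=kd+s$. For $N\unlhd G$, let $K_i(N)$ be the kernel of the action of $G$ on $\Gamma_i/N$, and define
\[
b(N)=\max\{\,|G_v:K_i(N)_v|\;:\; i\in\{1,2\},\ v\in V\Gamma_i\,\}.
\]
This is the largest order of a vertex-stabilizer in the groups induced by $G$ on $\Gamma_1/N$ and $\Gamma_2/N$. It is finite by Lemma~\ref{reducible}. We have $b(G)=1$, and our aim is to bound $b(1)$.

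Let $N/L$ be a chief factor of $G$ with $N_1N_2\le L$, and put $b=b(N)$. We call this factor \textbf{silent} if
\[
K_i(N)_v^{\Gamma_i(v)}=K_i(L)_v^{\Gamma_i(v)}\quad\text{for all }i\in\{1,2\}\text{ and }v\in V\Gamma_i.
\]
We show that $b(L)=b$ when $N/L$ is silent, and that $b(L)$ is $(b,d,k,s)$-bounded in any case.

For the second statement we apply Lemma~\ref{kernel}, for $i=1,2$, to the finite group $G/K_i(L)$ and to
\begin{equation}\label{data}
\Delta=\Gamma_i/L,\qquad M=NK_i(L)/K_i(L),\qquad D=K_i(N)/K_i(L).
\end{equation}
Here $M$ is either trivial or a minimal normal subgroup isomorphic to $N/L$. A vertex-stabilizer in $G/K_i(L)$ is generated by at most $r$ elements by Lemma~\ref{generators}, and its intersection with $D$ has index at most $b$ in it. So the vertex-stabilizers in $D$ are generated by at most $rb$ elements, and it is enough to bound their orders.

\subsection{When the chief factor is silent}
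Fix $i$. For every $v\in V\Gamma_i$, we have $K_i(N)_v=K_i(N)_v^{[1]}K_i(L)_v$. Hence
\[
K_i(N)_vK_i(L)\le K_i(N)_wK_i(L)
\]
for every arc $(v,w)$. By connectedness, the subgroup $K_i(N)_vK_i(L)$ does not depend on $v$. It therefore preserves every $L$-orbit. Thus $K_i(N)_v=K_i(L)_v$ for every $v$, and $b(L)=b$.

\subsection{When the chief factor is abelian}
Lemma~\ref{kernel} applies to~\eqref{data}, by~\ref{small} if $M=1$ and by~\ref{abelian} otherwise. So $b(L)$ is $(b,d,k,s)$-bounded.

\subsection{When the chief factor is non-abelian}
Write $N/L=\prod_{\omega\in\Omega}T_\omega\cong T^m$, and let $B$ and $\pi$ be as in~\eqref{pi}. By Lemma~\ref{divides}, both $|T|$ and the number $\kappa$ of Lemma~\ref{rate} are $(d,k,s)$-bounded. We need to bound $m$.

Fix $v_1\in V\Gamma_1$ and $v_2\in V\Gamma_2$. We claim that there is a $(b,d,k,s)$-bounded integer $b'$ with
\begin{equation}\label{eq:small}
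|\pi(B_{v_i})|\le b'\,2^{m/8}\quad\text{for }i=1,2.
\end{equation}
Since $K_i(N)\unlhd G$, the orbits of $K_i(N)$ on $\Omega$ have a common length $\ell_i$. As $N$ acts trivially on $\Omega$, equation~\eqref{frattini} shows that they are also the orbits of $K_i(N)_v$, for every $v\in V\Gamma_i$.

Suppose $\ell_i\ge8\kappa$. For every $v\in V\Gamma_i$, the orbits of $G_v$ on $\Omega$ have length at least $\ell_i$. Since $N_i\le L$, we may apply Lemma~\ref{rate} to the action of $G/N_i$ on $\Gamma_i$. It gives $|\pi(B_{v_i})|\le2^{m/8}$.

Suppose $\ell_i<8\kappa$. The group $K_i(N)_{v_i}$ is generated by at most $rb$ elements, and it acts by conjugation on $\bigcup_\omega T_\omega$ with orbits of length at most $8\kappa|T|$. By Lemma~\ref{fg}, it induces on $N/L$ a group of automorphisms of $(b,d,k,s)$-bounded order. The same then holds for $G_{v_i}$, and for its subgroup $B_{v_i}$. This proves~\eqref{eq:small}.

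Let $C=\ker\pi$. Then $C$ is the centralizer of $N/L$, so $N_1N_2\le C\unlhd G$. We have $|G:C|=|\pi(B)|\,|G:B|$, while $|G_{v_i}C:C|$ divides $|\pi(B_{v_i})|\,|G:B|$. As $|G:B|$ divides $m!$, Lemma~\ref{divides} implies that
\[
|\pi(B)|\quad\text{divides}\quad k'\,|\pi(B_{v_1})|\,|\pi(B_{v_2})|\,m!\,.
\]
Let $p$ be an odd prime dividing $|T|$. Then $p^m$ divides $|\pi(B)|$, whereas the $p$-part of $m!$ is at most $p^{m/(p-1)}\le p^{m/2}$. Comparing $p$-parts and using~\eqref{eq:small}, we find
\[
2^{m/2}\le p^{m/2}\le k'\,(b')^2\,2^{m/4}.
\]
Thus $m$ is $(b,d,k,s)$-bounded. Now Lemma~\ref{kernel}\,\ref{small} applies to~\eqref{data} with $t=|T|^m$, and $b(L)$ is $(b,d,k,s)$-bounded.

\subsection{Conclusion of the proof}
Descend from $G$ to $N_1N_2$ along a chief series of $G/N_1N_2$. The group $G$ has at most $k$ orbits on each $V\Gamma_i$. For each of these at most $2k$ orbits, choose a representative $v$. As $N$ descends, the local groups $K_i(N)_v^{\Gamma_i(v)}$ form a decreasing chain of subgroups of $\Sym(d)$. At a factor which is not silent, one of these chains drops. So fewer than $3kd$ factors are not silent.

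One further step leads from $N_1N_2$ to $1$. The normal subgroup $M=N_1N_2/N_i$ of $G/N_i$ acts on $\Gamma_i$ with vertex-stabilizers of order at most $s$. As before, the vertex-stabilizers in $K(M)$ are generated by at most $r\,b(N_1N_2)$ elements. By Lemma~\ref{kernel}\,\ref{small}, $b(1)$ is $(b(N_1N_2),d,k,s)$-bounded.

Altogether, the quantity $x=b(N)+d+k+s$ starts at $1+d+k+s\le\tow(1+d+k,s)$ and changes at most $3kd$ times. Each time it is replaced by a number at most $\tow(c_1,x)$, where $c_1$ is an absolute constant. Therefore
\[
|G_v:N_i|\le b(1)\le\tow(3c_1kd+1+d+k,\,s)\quad\text{for all }v\in V\Gamma_i.
\]
Finally, $|G:N_1N_2|\le k\cdot s!\cdot b(1)^2$ by Lemma~\ref{divides}. This proves Theorem~\ref{thrm:main1}.\qed

\begin{proof}[Proof of Corollary~$\ref{cor:main}$]
For~\eqref{cor:1}, let $Y$ have $k$ vertices, each of valency at most $d$. By Section~\ref{secCSC} and Theorem~\ref{thrm:main1}, if some finite cover of $Y$ is a product of two graphs, then so is some cover of degree at most $2\,\tow(2ckd,1)$. There are finitely many such covers, and they can be listed and inspected.

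For~\eqref{cor:2}, let $d=2\max\{|Q|,|\Sigma|\}$. By Lemmas~\ref{automaton} and~\ref{reducible} and Theorem~\ref{thrm:main1}, the group $\langle\mathcal A\rangle$ is either infinite or of order at most $\tow(cd,1)$. It is decidable whether two words of states induce the same permutation of $\Sigma^*$, see~\cite{GNS}. For $n=1,2,\dots$, count the permutations induced by the words of states of length at most $n$. If the count is the same for two consecutive values of $n$, these permutations form a finite monoid, and hence they form the whole group. Otherwise the count eventually exceeds $\tow(cd,1)$, and the group is infinite.
\end{proof}

\section{Proof of Theorem~\ref{thrm:main2}}\label{secMain2}
Let $\mathcal A_h$ have states $q_{j,e}$, for $0\le j<h$ and $e\in\mathbb Z_3$, and letters $x_{j,\beta}$, for $1\le j\le h$ and $\beta\in\{0,1\}$. We call $j$ the \textbf{type} of the state or letter, and $\beta$ the \textbf{bit} of the letter. Define
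\[
q_{j,e}|x_{j,1}=q_{j,e+1}\quad(1\le j<h),\qquad x_{j+1,\beta}\cdot q_{j,1}=x_{j+1,1-\beta}\quad(0\le j<h).
\]
In all the remaining cases, put $q|x=q$ and $x\cdot q=x$. So a state of type $j$ adds up the bits of type $j$ modulo $3$, and it flips the bits of type $j+1$ while its counter equals $1$. For each pair of types, either the letter is unchanged and permutes the states, or the state is unchanged and permutes the letters. Hence $\mathcal A_h$ is bireversible.

\subsection{The group is finite}
Let $E$ be the set of permutations of $\Sigma^*$ which preserve the sequence of types of a word, and which change each bit of type $j$ by an amount (modulo $2$) depending only on its position, on the sequence of types and on the bits of types less than $j$. The set $E$ contains the states and is closed under composition. Let $E_j$ consist of the elements of $E$ which fix all bits of type at most $j$, so that $E_0=E$ and $E_h=1$. Under composition in $E_{j-1}$, the changes in the bits of type $j$ add up. It follows that $E$ is a group and that each $E_{j-1}/E_j$ is an elementary abelian $2$-group. Its finitely generated subgroup $\langle\mathcal A_h\rangle$ is therefore finite.

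\subsection{The group is large}
For $w\in\Sigma^*$, let $\nu_j(w)\in\mathbb Z_3$ be the number of occurrences of $x_{j,1}$ in $w$, taken modulo $3$.

\begin{lem}\label{tower}
Let $1\le j\le h$ and let $n=\tow(j,1)$. There are words $u_1,\dots,u_n$ in the states of type less than $j$, and words $w_1,\dots,w_n$ in the letters of type at most $j$, such that, for all $a,b\in\{1,\dots,n\}$,
\[
u_a|w_b=u_a\qquad\text{and}\qquad\nu_j(w_b\cdot u_a)=\begin{cases}1&\text{if }a=b,\\0&\text{if }a\ne b.\end{cases}
\]
\end{lem}
\begin{proof}
For $j=1$, take $u_1=q_{0,0}$, $u_2=q_{0,1}$, $w_1=x_{1,1}$ and $w_2=x_{1,0}$. Suppose that the words have been found for some $j<h$.

For $S\subseteq\{1,\dots,n\}$, let $w_S$ be the concatenation of the words $w_b$ with $b\in S$. By~\eqref{cocycle}, $\nu_j(w_S\cdot u_a)$ equals $1$ if $a\in S$, and $0$ otherwise. Let $t=|\langle\mathcal A_h\rangle|$ and put
\[
U_a=u_a\,q_{j,0}\,u_a^{\,t-1}.
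\]
Apply $U_a$ to the word $w_S\,x_{j+1,\beta}$. The factor $u_a$ changes only the prefix $w_S$. The state $q_{j,0}$ then changes only the last letter, and it does so precisely when $a\in S$. Finally, $u_a^{\,t-1}$ restores the prefix. For $R\subseteq\{1,\dots,n\}$, let $U_R$ be the concatenation of the words $U_a$ with $a\in R$. Then $U_R$ fixes the prefix $w_S$ and adds $|R\cap S|$, modulo $2$, to the last bit.

Each $w_S$ permutes the words of states of any given length. So there is $f\ge1$ such that $U_R|w_S^{\,f}=U_R$ for all $R$ and $S$. Put
\[
y_{S,\beta}=w_S\,x_{j+1,\beta}\,w_S^{\,f-1},\qquad z_S=y_{S,1}\,y_{S,0}\,y_{S,0}.
\]
A letter of type $j+1$ does not change the states of type at most $j$, so $U_R|y_{S,\beta}=U_R$. Moreover, $y_{S,\beta}\cdot U_R$ contains exactly one letter of type $j+1$, whose bit is $\beta+|R\cap S|$ modulo $2$. By~\eqref{cocycle},
\[
U_R|z_S=U_R\qquad\text{and}\qquad\nu_{j+1}(z_S\cdot U_R)=(-1)^{|R\cap S|}\in\mathbb Z_3.
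\]

The square of the matrix $\big((-1)^{|R\cap S|}\big)_{R,S}$ is $2^n$ times the identity, so this matrix is invertible over $\mathbb Z_3$. Using~\eqref{cocycle} once more, every function from the subsets of $\{1,\dots,n\}$ to $\mathbb Z_3$ has the form $R\mapsto\nu_{j+1}(z\cdot U_R)$, where $z$ is a concatenation of words $z_S$. Any such $z$ satisfies $U_R|z=U_R$ for all $R$. Choosing the $2^n$ functions which are $1$ at one subset and $0$ elsewhere, we obtain the statement for $j+1$.
\end{proof}

The words $u_1,\dots,u_n$ given by Lemma~\ref{tower} for $j=h$ induce pairwise distinct permutations of $\Sigma^*$. Hence $|\langle\mathcal A_h\rangle|\ge\tow(h,1)$, and Theorem~\ref{thrm:main2} is proved.\qed

\end{document}
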